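\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=28mm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cory}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\rnd}{\mathtt{rnd}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cla}{Cla}
\DeclareMathOperator{\Rel}{Rel}
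\DeclareMathOperator{\si}{si}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\deb}{deb}
\DeclareMathOperator{\cre}{cr}

\begin{document}

\title{Borel version of the Local Lemma for amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local lemma has a Borel satisfying assignment whenever the dependency graph is uniformly Borel amenable. The probabilities only need to obey the usual bound, or more generally Shearer's condition with a uniform slack. In particular the Borel local lemma holds for all Borel actions of all countable amenable groups. The same conclusion holds for graphs of finite asymptotic separation index, and for all graphs of bounded degree after a null or a meager set is removed. This extends the theorem of Csóka, Grabowski, Máthé, Pikhurko and Tyros on graphs of subexponential growth and answers two of their questions. The main tool is a version of the Moser-Tardos algorithm in which each clause learns which of its variables it should resample.
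\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\textbf{Conventions.} We identify $n\in\N$ with $\{0,\ldots,n-1\}$. A self-loop contributes $1$ to the degree of its vertex. For a graph $G$ we write $B_G(x,r)$ for the ball of radius $r$ around $x$, and $G^r$ for the graph which joins the vertices at distance at most $r$. The positive part of a real vector $y$ is $y^+$, and its Euclidean norm is $\|y\|$.

\medskip
\textbf{Local Lemma.} A \emph{problem} $\Pi$ consists of a set $V$ of \emph{variables}, a probability space $\La$ of \emph{values}, and a set $X$ of \emph{clauses}. Every clause $x$ has a finite non-empty set $\Var(x)\subset V$ of variables and a \emph{local rule} $\mathbf R(x)\subset\La^{\Var(x)}$. A function $f\colon V\to\La$ \emph{violates} $x$ if its restriction to $\Var(x)$ is not in $\mathbf R(x)$, and it is a \emph{solution} if it violates no clause. Let $p(x)$ be the probability that independent random values violate $x$, and let $p(\Pi):=\sup_x p(x)$. The dependency graph $\Rel(\Pi)$ joins two clauses, possibly equal, if they share a variable. We always assume that its maximal degree $\De$ is finite.

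The local lemma of Erd\H{o}s and Lovász \cite{EL}, in its usual form, gives a solution when $p(\Pi)\le\frac1{e\De}$. For abstract events, the weakest sufficient condition in terms of the probabilities and the dependency graph was found by Shearer \cite{Sh}. Given a finite set $A\subset X$ and numbers $z(x)$, let
$$
Z_A(z):=\sum_{I}\prod_{x\in I}(-z(x)),
$$
where $I$ runs over those subsets of $A$ in which no two distinct clauses are adjacent. Shearer's condition is that $Z_A(p)>0$ for all $A$. We use it with a uniform slack:
\begin{equation}\label{S}\tag{S}
\text{there is $\eps>0$ such that $Z_A(p+\eps)>0$ for all finite $A\subset X$.}
\end{equation}
By \cite{Sh} (see also \cite{SS}), condition \eqref{S} holds if $p(\Pi)<\frac{(\De-1)^{\De-1}}{\De^\De}$. In particular it holds if $p(\Pi)\le\frac1{e\De}$.

\medskip
\textbf{Borel Local Lemma.} Suppose now that $\Pi$ is a \emph{Borel problem}, i.e.\ $V$, $X$ and $\La$ are standard Borel spaces and all the data are Borel. Csóka, Grabowski, Máthé, Pikhurko and Tyros \cite{CGMPT,CGMPT2} proved, for finite $\La$, that there is a Borel solution if $p(x)<\frac1{e\De}$ for all $x$ and $\Rel(\Pi)$ is of uniformly subexponential growth. We replace the growth assumption with amenability, in the following sense.

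\begin{definition}[Elek and Timár \cite{ET}]\label{uba}
A Borel graph $G$ of bounded degree is \emph{uniformly Borel amenable} if for every $\delta>0$ there are $R\in\N$ and a Borel family of probability measures $\phi_x$ on $B_G(x,R)$, $x\in V(G)$, such that $\|\phi_x-\phi_y\|_1\le\delta$ whenever $x$ and $y$ are adjacent.
\end{definition}

We also treat a second class of graphs. The \emph{separation index} $\si(G)$ is the least $s$ such that $V(G)$ has a partition into $s+1$ Borel sets, each inducing a graph with finite components. The \emph{asymptotic separation index} of $G$ is $\sup_r\si(G^r)$, see \cite{CJMST23}.

\begin{theorem}[Borel Local Lemma]\label{main}
Let $\Pi$ be a Borel problem which satisfies \eqref{S}. Suppose that at least one of the following holds:
\begin{enumerate}[(a),nosep]
\item $\Rel(\Pi)$ is uniformly Borel amenable;
\item $\liminf_{r\to\infty}\frac1r\log\bigl(1+\si(\Rel(\Pi)^r)\bigr)=0$.
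\end{enumerate}
Then $\Pi$ has a Borel solution.
\end{theorem}

No geometric assumption is needed if we may discard a small set. Call a set $Y\subset V$ \emph{invariant} if it contains every set $\Var(x)$ which it meets. A \emph{solution on $Y$} is a function $Y\to\La$ which violates no clause with variables in $Y$.

\begin{theorem}[Measurable Local Lemma]\label{meas}
Let $\Pi$ be a Borel problem which satisfies \eqref{S}. For every Borel probability measure on $V$ there is a Borel solution on an invariant conull Borel set. For every compatible Polish topology on $V$ there is a Borel solution on an invariant comeager Borel set.
\end{theorem}

\begin{cory}\label{groups}
Let a countable group $\Ga$ act on a standard Borel space $V$ by Borel bijections, and let $\gamma_0,\ldots,\gamma_{k-1}\in\Ga$. Let $\Pi$ be a Borel problem with $X=V$, $\Var(x)=\{\gamma_i.x\colon i\in k\}$ and $p(\Pi)\le\frac1{e\De}$. If $\Ga$ is amenable then $\Pi$ has a Borel solution. For arbitrary $\Ga$, and any Borel probability measure on $V$, it has a Borel solution on an invariant conull Borel set.
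\end{cory}

Both parts of the corollary were left as open questions in \cite[Section 1]{CGMPT}.

\begin{remarks}
\begin{enumerate}[(i),wide,nosep]
\item Graphs of uniformly subexponential growth satisfy (a), by Lemma~\ref{examples}. So Theorem~\ref{main} contains the Borel local lemma of \cite{CGMPT}, as well as its extension to arbitrary $\La$ in \cite[Theorem 1.12]{BY}.
\item Some geometric assumption in Theorem~\ref{main} is necessary, and hyperfiniteness is not enough \cite{CJMST20}.
\item Graphs of finite asymptotic separation index satisfy (b). So do the graphs of subexponential Borel dimension growth studied by Grebík, Marks, Rozho\v{n} and Shinko \cite{GMRS}. They conjecture that all Borel actions of finitely generated amenable groups have the latter property. Our proof of case (a) does not go through (b).
\end{enumerate}
\end{remarks}

\textbf{The Moser-Tardos algorithm with ledgers.} The algorithm of Moser and Tardos \cite{MT} keeps resampling the variables of violated clauses. It is made Borel in \cite{CGMPT} by letting distant variables use the same random bits. A counting argument then shows that many resamplings inside a finite set force many resamplings on its boundary. Under subexponential growth this bounds the number of resamplings. Amenability alone does not seem to, because the resamplings could concentrate on an embedded regular tree.

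We therefore let a violated clause resample only some of its variables. Amenability gives a fractional cover of $V$ by finite sets, and each of these sets keeps a ledger of the resamplings which it sees. A clause ranks its variables according to the averaged ledger entries, and the ranking decides what it resamples. We show that this algorithm converges if $p(\Pi)\le\exp(-O(\log^2D))$, where $D$ bounds the degrees.

The second ingredient is Theorem~\ref{amplify}, which holds on all graphs of bounded degree. It reduces a problem satisfying \eqref{S} to problems whose clauses are balls of radius $r$ and fail with probability doubly exponentially small in $r$. The key step is to look for an assignment which remains good when any fixed proportion of it is resampled. Where the search fails, we can then fade the assignment out gradually, and what remains is again an instance of the local lemma.

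\medskip
\textbf{Previous results and open questions.} The closest results beyond \cite{CGMPT} are the following. Bernshteyn and Yu \cite{BY} find a Borel solution if the exponential growth rate of $\Rel(\Pi)$ is less than $s$ and $p(\Pi)(e\De)^s<1$. Bernshteyn and Weilacher \cite{BW} find one if the separation index is at most $s$ and $p(\Pi)(e\De)^{s+1}\le1$. For free actions of the lamplighter group, for example, the latter condition reads $p(\Pi)(e\De)^2\le1$. These two theorems also apply to graphs which satisfy neither (a) nor (b), so Theorem~\ref{main} does not subsume them.

Measurable solutions under the usual bound were obtained for Bernoulli shifts and their extensions by Kun \cite{Kun} and Bernshteyn \cite{Ber19}, and were announced for free actions of amenable groups in \cite{CGMPT}. For general graphs Bernshteyn \cite{Ber23} needs $p(\Pi)\De^8\le2^{-15}$; see \cite[Problem 8.1]{Ber20} for the question about the usual bound. We use the results of \cite{BW} and \cite{Ber23} to deduce case (b) and Theorem~\ref{meas} from our reduction. Amenability was recently shown to give comparison and F\o lner tilings by Glasner and Liu \cite{GL} and Elek and Timár \cite{ET2}; we do not use their methods.

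Several ideas in the proofs are borrowed. Shared randomness and the ball-growing argument of Lemma~\ref{slow} come from \cite{CGMPT}. Lemma~\ref{loads} adapts the derandomization in \cite{MT}, and the connection with Shearer's condition is due to Kolipaka and Szegedy \cite{KS}. Resampling one summand of a large sum is the partial resampling of Harris and Srinivasan \cite{HS}. Showing that the unsolved part has small components goes back to Beck \cite{Beck}. Thresholds for conditional probabilities like those in Section~\ref{ledgers} appear in \cite{FG,BW}, and our quadratic potentials are those of Blackwell's approachability theorem \cite{Bl}. Reductions to problems with smaller probabilities of failure appear in \cite{CP,FG,Ber23,BY,FGHMN}, where they start from a stronger bound on $p(\Pi)$, a fast distributed algorithm, or a growth assumption.

We do not know a characterization of the Borel graphs for which the conclusion of Theorem~\ref{main} holds.

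\subsection{Basic notation and definitions}
From now on all problems are Borel. To be precise, we fix a Borel linear order on $V$ and demand that $x\mapsto\Var(x)$ is Borel and that $\{(x,f)\colon f\in\mathbf R(x)\}$ is a Borel subset of $X\times\bigsqcup_n\La^n$. Ties are always broken by such fixed orders. We often use the fact that a Borel graph of bounded degree has a proper Borel coloring with finitely many colors \cite{KST}. Every step of our algorithms is a local rule applied to Borel data, and so it is Borel by the Lusin-Novikov theorem.

For $v\in V$ let $\Cla(v):=\{x\colon v\in\Var(x)\}$. The \emph{load} of $v$ is $\sum_{x\in\Cla(v)}p(x)$. Let $H(\Pi)$ be the graph on $V$ which joins two variables if they belong to a common clause. We say that $\Pi$ is \emph{bounded by $D$} if $\La$ is a finite set with the uniform measure and all the sets $\Var(x)$ and $\Cla(v)$ have at most $D$ elements. Balls of radius $r$ in $H(\Pi)$ then have at most $D^{2r}$ points. The general case is reduced to the bounded one in Lemma~\ref{finite}.

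\section{Moser-Tardos algorithm}

\subsection{Runs with limited randomness}\label{runs}
Let $\Pi$ be a bounded problem. A \emph{run} uses a Borel \emph{table} $T\colon V\times\N\to\La$ and a Borel coloring $\chi\colon X\to l$, where $l\in\N$, in which distinct adjacent clauses have different colors. Every variable $v$ has a \emph{counter} $h(v)$, initially $0$, and its current value is $T(v,h(v))$. To \emph{resample} $v$ is to increase $h(v)$ by $1$. In step $i=0,1,\ldots$ every currently violated clause $x$ with $\chi(x)\equiv i\pmod l$ makes a \emph{move}, i.e.\ it resamples a non-empty subset of $\Var(x)$ chosen by some Borel rule. In a \emph{standard run} this subset is the whole of $\Var(x)$.

If every clause makes finitely many moves, then the values stabilize pointwise and the limit is a Borel solution. Indeed, a clause violated by the limit would move infinitely often.

As in \cite{CGMPT}, a run has \emph{limited randomness} if $T(v,i)=\rnd(\pi(v),i)$, where $\rnd\in\La^{\N\times\N}$ and $\pi\colon V\to\N$ is a Borel function with finite image.

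\subsection{Moser-Tardos algorithm with ledgers}\label{ledgers}
In this subsection $\Pi$ is bounded by $D$ and $H(\Pi)$ is uniformly Borel amenable. Amenability enters only through the next lemma.

\begin{lemma}\label{clusters}
There is a Borel family of finite subsets of $V$, called \emph{clusters}, of uniformly bounded diameter in $H(\Pi)$, and there are Borel weights $w(C)>0$, such that for every clause $x$
\begin{equation}\label{cover}
\sum_{C\supset\Var(x)}w(C)\ge\frac12
\qquad\text{and}\qquad
\sum_{C\cap\Var(x)\ne\emptyset}w(C)\le2.
\end{equation}
\end{lemma}

\begin{proof}
Take the measures $\phi_v$ for $\delta=\frac1{2D}$. For $u\in V$ and $s>0$ let $C(u,s):=\{v\colon\phi_v(u)>s\}$. This set lies in the ball of radius $R$ around $u$. For a finite non-empty set $C$ let $w(C)$ be the sum over $u$ of the Lebesgue measures of $\{s>0\colon C(u,s)=C\}$. The clusters are the sets of positive weight.

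The clusters containing $v$ have total weight $1$, and those containing exactly one of $v,v'$ have total weight $\|\phi_v-\phi_{v'}\|_1$. So the clusters which meet $\Var(x)$ without containing it have total weight at most $D\delta=\frac12$, and \eqref{cover} follows.
\end{proof}

We set
\begin{equation}\label{constants}
L:=\lceil\log_2(16D^2)\rceil,\qquad q:=(3LD^2)^{-9},\qquad\gamma:=\frac1{4D^2},
\end{equation}
and we assume that $p(\Pi)<q^L$.

A \emph{ranking} of a clause $x$ is a partition of $\Var(x)$ into sets $W_1,\ldots,W_L$, some of which may be empty. Let $Q_j:=W_1\cup\ldots\cup W_j$, with $Q_0=\emptyset$. For an assignment $f$ let $P_j(f)$ be the probability that $x$ is violated by a random assignment conditioned to agree with $f$ on $Q_j$. For $j\ge1$ let
$$
E_j:=\{f\in\La^{Q_j}\colon P_{j-1}(f)<q^{L-j+1}\text{ and }P_j(f)\ge q^{L-j}\}.
$$
By Markov's inequality,
\begin{equation}\label{markov}
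\text{given any values on $Q_{j-1}$, the probability of $E_j$ is at most $q$.}
\end{equation}
If $f$ violates $x$ then $P_0(f)<q^L$ and $P_L(f)=1$. Hence the least $j$ with $P_j(f)\ge q^{L-j}$ is positive. We call it the \emph{critical index}. For this $j$ the restriction of $f$ to $Q_j$ is in $E_j$, and $W_j\ne\emptyset$ because $P_j(f)\ne P_{j-1}(f)$.

A vector $\lambda\in[0,\infty)^{\Var(x)}$ with maximal entry $M$ \emph{determines} the ranking
$$
W_j:=\{v\colon 2^{-j}M<\lambda(v)\le2^{1-j}M\}\quad(j<L),\qquad
W_L:=\{v\colon\lambda(v)\le2^{1-L}M\}.
$$

We can now describe the algorithm. It is a run with limited randomness. We choose $\pi$ to be injective on every cluster, and we choose $\chi$ so that no cluster meets the variables of two distinct clauses of the same color. Every cluster $C$ has a \emph{ledger} $\beta_C\in\R^C$. Every clause $x$ has a ledger $\alpha_x\in\R^{\Var(x)}$ and a ranking. Initially all the ledgers are zero and the rankings are determined by the zero vector. A move $m$ of a violated clause $x$ consists of the following operations.

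\begin{enumerate}[(1)]
\item Let $j$ be the critical index for the current values and the current ranking of $x$. Put $W(m):=W_j$ and $Q(m):=Q_j$. Resample the variables in $W(m)$.
\item Every cluster $C$ which meets $W(m)$ \emph{debits} one point of $W(m)\cap C$ at which $\beta_C$ is largest. Every cluster $C$ which contains $Q(m)$ \emph{credits} one point of $Q(m)$ at which $\beta_C$ is smallest. After these points have been selected, $\beta_C$ is decreased by $1$ at the debited point and increased by $9$ at the credited point.
\item Let $\deb_m(v)$ and $\cre_m(v)$ be the total weights of the clusters which debited $v$ and credited $v$, respectively. Add $\deb_m-8\cre_m-\gamma\mathbf 1$ to $\alpha_x$.
\item If the number of moves made by $x$ is now a perfect square, replace the ranking of $x$ with the one determined by $\alpha_x^+$.
\end{enumerate}

Note that $\deb_m$ is supported on $W(m)$ and $\cre_m$ is supported on $Q(m)$. By \eqref{cover},
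\begin{equation}\label{masses}
\|\deb_m\|_1\le2\qquad\text{and}\qquad\tfrac12\le\|\cre_m\|_1\le2.
\end{equation}
We analyze this algorithm in Section~\ref{analysis}.

\section{Preliminaries on trees and words}

\subsection{Counting trees}
Let $A$ be a countable set of \emph{letters} with a reflexive symmetric relation $\sim$. An \emph{$A$-tree} is a finite rooted tree, taken up to isomorphism, whose nodes are labelled by letters so that the children of each node have distinct labels, all related to the label of that node. Given $z\colon A\to[0,\infty)$, the \emph{weight} $z(\cdot)$ of a tree, a word or a finite set of letters is the product of the values of $z$ over its letters. The following estimate is standard; compare \cite{KP}.

\begin{lemma}\label{trees}
Let $s\colon A\to[0,\infty)$ satisfy $\sum_{a'\sim a}z(a')e^{s(a')}\le s(a)$ for all $a$. Then the $A$-trees with root labelled $a$ have total weight at most $z(a)e^{s(a)}$. The same bound holds for the finite connected subsets of $A$ which contain $a$.
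\end{lemma}

\begin{proof}
By induction on the height, the trees of bounded height have total weight at most $z(a)\prod_{a'\sim a}(1+z(a')e^{s(a')})\le z(a)e^{s(a)}$. For the second statement choose a spanning tree in each connected set.
\end{proof}

\subsection{Counting words}
Two words are \emph{equivalent} if one arises from the other by repeatedly swapping consecutive unrelated letters.

\begin{lemma}\label{words}
If $A$ is finite and $\sum_{a'\sim a}z(a')\le\frac13$ for all $a$, then the total weight of the equivalence classes of words is finite.
\end{lemma}

\begin{proof}
Choose a word in each class. A position in it has \emph{depth} $0$ if no later position carries a related letter. Otherwise its depth is one more than the largest depth of such a later position, and we choose one which attains the maximum as its parent. Positions of equal depth carry unrelated letters, so we obtain a set of $A$-trees with distinct root labels. The word is equivalent to any listing of its letters by decreasing depth, so these trees determine its class. By Lemma~\ref{trees} with $s\equiv1$, the total weight is at most $\prod_a(1+ez(a))$.
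\end{proof}

A non-empty word is a \emph{pyramid} if every letter except the last one is related to some later letter. We identify equivalent pyramids and write $|y|$ for the length of a pyramid $y$. Let now $A$ be a finite set of clauses, related if they are adjacent in $\Rel(\Pi)$. We need two known facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} As formal power series, $-\log Z_A(z)=\sum_y z(y)/|y|$, where $y$ runs over the pyramids with letters in $A$ (Viennot \cite{Vi}).
\item\label{F2} If $r\colon A\to[0,\infty)$ and $Z_{A'}(r)>0$ for all $A'\subset A$, then $Z_A$ has no zeros in the complex polydisc $|z|\le r$ (Scott and Sokal \cite[Theorem 2.10]{SS}). In particular, if $0\le z\le r$ then $Z_A(z)>0$ and the series in \ref{F1} converges to $-\log Z_A(z)$.
\end{enumerate}

\begin{lemma}\label{pyramids}
Suppose that \eqref{S} holds with $\eps$. For every clause $x$, the sum of $(1+\eps/2)^{|y|}\,p(y)/|y|$ over the pyramids $y$ which contain $x$ is at most $\log(2/\eps)$.
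\end{lemma}

\begin{proof}
Let $r:=p+\eps$ and $z:=p+\eps/2\ge(1+\eps/2)p$. Note that $r(x)<1$, since $Z_{\{x\}}(r)>0$. Let $A$ be a finite set containing $x$. Starting from $z$, let us vary only the coordinate $x$. Then $Z_A$ is an affine function which equals $Z_{A\setminus\{x\}}(z)$ at $0$ and is positive at $r(x)$ by \ref{F2}. Hence
$$
Z_A(z)\ge\Bigl(1-\frac{z(x)}{r(x)}\Bigr)Z_{A\setminus\{x\}}(z)\ge\frac\eps2\,Z_{A\setminus\{x\}}(z).
$$
By \ref{F1}, the sum of $z(y)/|y|$ over the pyramids with letters in $A$ which contain $x$ is $\log(Z_{A\setminus\{x\}}(z)/Z_A(z))\le\log(2/\eps)$. Since $A$ is arbitrary, we are done.
\end{proof}

\subsection{Typical tables}
Fix a finite set $\La$ with the uniform measure. A \emph{scheme} on a finite set $F\subset\N$ is a finite set of letters, where each letter $a$ comes with sets $\emptyset\ne W(a)\subset Q(a)\subset F$, an event $E(a)\subset\La^{Q(a)}$, and positive rationals $q(a)$ and $z(a)$. Two letters are related if their sets $Q$ intersect. We demand that for every $a$
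\begin{enumerate}[(i),nosep]
\item given any values on $Q(a)\setminus W(a)$, the probability of $E(a)$ is at most $q(a)$;
\item $\sum_{a'\sim a}z(a')\le\frac13$.
\end{enumerate}
Up to renaming the letters there are countably many schemes. A letter is \emph{blank on $W$} if $W(a)=Q(a)=W$, $E(a)=\La^W$ and $q(a)=1$.

Let $\rnd\in\La^{\N\times\N}$ and $h\in\N^F$. A word $a_1\ldots a_m$ is \emph{legal from $h$} if for every $i$ the function
$$
v\mapsto\rnd\bigl(v,\ h(v)+|\{j<i\colon v\in W(a_j)\}|\bigr),\qquad v\in Q(a_i),
$$
belongs to $E(a_i)$. This depends only on the equivalence class of the word.

\begin{lemma}\label{typical}
Almost every $\rnd$ has the following property. For every scheme there is a constant $c$ such that for all $h\in\N^F$ and all words $a_1\ldots a_m$ legal from $h$ we have
\begin{equation}\label{incompressible}
\prod_{i=1}^m\frac{z(a_i)}{q(a_i)}\le c\prod_{v\in F}(1+h(v))^2.
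\end{equation}
\end{lemma}

\begin{proof}
It is enough to treat one scheme. The entries of $\rnd$ which $a_1$ inspects on $W(a_1)$ are not inspected by any later letter. Conditioning on all the other entries and using induction, we see that a given word is legal from $h$ with probability at most $\prod_i q(a_i)$.

Let $Y_h$ be the sum of the left-hand sides of \eqref{incompressible} over the classes of words legal from $h$. Then $\E Y_h$ is at most the total weight of all classes, which is finite by Lemma~\ref{words} and does not depend on $h$. Therefore $c:=\sum_h Y_h\prod_v(1+h(v))^{-2}$ is almost surely finite.
\end{proof}

We call such an element $\rnd$ \emph{typical}. Consider a run with limited randomness and typical $\rnd$. If $\pi$ is injective on $F\subset V$, we identify $F$ with $\pi(F)$ and speak of schemes on $F$. As long as no clause has made more than $n\ge2$ moves, all counters are $O(n)$, and so the logarithm of the right-hand side of \eqref{incompressible} is $O(\log n)$. This bound is uniform over any finite collection of schemes.

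\section{Making the probability of failure small}

In this section we prove the following reduction.

\begin{theorem}\label{amplify}
Let $\Pi$ be a bounded problem which satisfies \eqref{S}, and let $H:=H(\Pi)$. There is $\kappa>0$ such that for every sufficiently large $r$ there is a bounded problem $\Pi_r$ with the following properties.
\begin{enumerate}[(i),nosep]
\item Its set of variables is $V$. It has one clause for each $v\in V$, and the variables of this clause are $B_H(v,r)$.
\item $p(\Pi_r)\le\exp(-e^{\kappa r})$.
\item If $\Pi_r$ has a Borel solution on an invariant Borel set, then so does $\Pi$, on the same set.
\end{enumerate}
\end{theorem}

\subsection{Graphs of slow growth}
We start with a variant of the theorem of \cite{CGMPT} in which the hypothesis concerns the loads.

\begin{lemma}\label{slow}
For all $K,D\ge1$ there are $\eta>0$ and $R_0\ge1$ with the following property. Let $\Pi$ be a bounded problem in which $|\Var(x)|\le K$ for all $x$, $|\Cla(v)|\le D$ for all $v$, and all loads are at most $\frac1{12K}$. If for some $R\ge R_0$ every ball of radius $R$ in $H(\Pi)$ has at most $e^{\eta R}$ points, then $\Pi$ has a Borel solution.
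\end{lemma}

\begin{proof}
Let $a:=\log_2(6KD)$ and $\eta:=\frac12\log(1+1/a)$. Choose $R_0$ so that $(1+1/a)^{R-1}>De^{\eta R}$ for all $R\ge R_0$. We may discard the clauses with $p(x)=0$. Take a standard run with limited randomness, where $\rnd$ is typical and $\pi$ is injective on all balls of radius $R$.

Stop the run after finitely many steps. Let $n$ be the largest number of moves made by a clause, and let $v$ be a variable of such a clause. We may assume $n\ge2$. Let $I_r$ be the number of moves made by the clauses with all variables in $B(v,r)$. Then $I_1\ge n$ and $I_R\le De^{\eta R}n$.

For $1\le r<R$ consider the following scheme on $F:=B(v,r)$. The letters are the clauses which have a variable in $F$. If $\Var(x)\subset F$ then $W(x)=Q(x)=\Var(x)$, the event $E(x)$ is that $x$ is violated, $q(x)=p(x)$ and $z(x)=2p(x)$. Otherwise $x$ is blank on $\Var(x)\cap F$ and $z(x)=\frac1{6KD}$. The letters related to a given one have total weight at most $K(\frac2{12K}+\frac D{6KD})=\frac13$. Since $\pi$ has finite image, only finitely many schemes arise in this way.

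The moves of these clauses, in chronological order, form a word legal from $0$. At most $I_{r+1}-I_r$ of its letters are of the second kind. So \eqref{incompressible} gives $I_r\le a(I_{r+1}-I_r)+O(\log n)$, with a constant independent of $v$ and of the stopping time. By induction,
$$
(1+1/a)^{R-1}n-O(\log n)\le I_R\le De^{\eta R}n.
$$
Hence $n$ is bounded independently of the stopping time, and the run converges.
\end{proof}

\subsection{Making the loads small}
For the rest of the section $\Pi$ is as in Theorem~\ref{amplify} and is bounded by $D$.

\begin{lemma}\label{loads}
There is $\sigma>0$ such that for arbitrarily large $K\in\N$ there is a bounded problem $\Pi'$ with variables $V$ and the following properties.
\begin{enumerate}[(i),nosep]
\item The variables of each clause form a connected set in $H$ of size at most $K$.
\item All loads are at most $e^{-\sigma K}$.
\item If $Y$ is a Borel set invariant for $\Pi$, and $\Pi'$ has a Borel solution on $Y$, then so does $\Pi$.
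\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be large and $K:=D\De k$. The values of $\Pi'$ are $\La':=\La^{\De k}$, so that an assignment is a finite table $T\colon V\times\De k\to\La$. The clauses of $\Pi'$ are the pyramids $y=x_1\ldots x_m$ of clauses of $\Pi$ with $k\le m\le\De k$, and $\Var(y):=\bigcup_i\Var(x_i)$. This gives (i). We declare that $T$ violates $y$ if for every $i$ the function
$$
v\mapsto T\bigl(v,|\{j<i\colon v\in\Var(x_j)\}|\bigr)
$$
violates $x_i$. Different indices $i$ inspect disjoint sets of entries, so this has probability $p(y)=\prod_i p(x_i)$. By Lemma~\ref{pyramids} every load is at most $D\cdot\De k\,(1+\eps/2)^{-k}\log(2/\eps)$, which gives (ii).

Let $T$ be a Borel solution of $\Pi'$ on $Y$, and consider a standard run on $Y$ with the table $T$. The \emph{history} of a move is the smallest set of moves which contains it and which, together with any move, contains all the earlier moves of adjacent clauses. Listed chronologically, a history is a pyramid, and the entries displayed above are the ones which were current at its moves. So no history has length between $k$ and $\De k$.

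The history of a move of $x$ consists of that move and of the histories of the latest earlier moves of the at most $\De$ clauses adjacent to $x$. If these histories are shorter than $k$, then the new one has length at most $1+\De(k-1)\le\De k$, and hence it is also shorter than $k$. By induction all histories are shorter than $k$. The moves which have resampled a given variable all lie in the history of the latest of them. Thus the counters stay below $k$, the table is never exhausted, and the run converges.
\end{proof}

\subsection{Robust assignments}\label{robust}
We fix $K$ and $\Pi'$ as in Lemma~\ref{loads}, and we put
$$
t:=K^3,\qquad\xi:=\frac1{12K^4},\qquad d:=D^{2K},\qquad\rho:=2K+5.
$$
We take $K$ so large that
\begin{equation}\label{largeK}
12eK^9e^{-\sigma K}\le\frac{e^{-4}}K\qquad\text{and}\qquad e^{-t}\le d^{-\rho}.
\end{equation}
In this subsection clauses are those of $\Pi'$, and distances are measured in $H':=H(\Pi')$. Since $H'\subset H^K$, a ball of radius $i$ has at most $d^i$ points.

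For $f\colon V\to\La'$ and $\theta\colon V\to\{0,\ldots,K\}$ consider the following random assignment. Independently of the others, each variable $v$ keeps the value $f(v)$ with probability $\theta(v)/K$, and otherwise gets a uniformly random value. Let $p_{f,\theta}(y)$ be the probability that this assignment violates $y$. Let $\psi_y(f)$ be the maximum of $p_{f,\theta}(y)$ over those $\theta$ whose values on $\Var(y)$ differ from each other by at most $1$. It depends only on the restriction of $f$ to $\Var(y)$.

\begin{lemma}\label{mean}
For uniformly random $f$ we have $\E\psi_y(f)\le eKp(y)$.
\end{lemma}

\begin{proof}
Let $\mu$ be the uniform measure on $\La'$ and let $j\in K$. If $\theta(v)\in\{j,j+1\}$ then the law of the value of $v$ is dominated by the measure
$$
\nu_{j,v}:=\tfrac{j+1}K\,\delta_{f(v)}+\tfrac{K-j}K\,\mu.
$$
So $\psi_y(f)$ is at most the sum over $j\in K$ of the mass which $\prod_{v\in\Var(y)}\nu_{j,v}$ gives to the assignments violating $y$. For fixed $j$ the random measures $\nu_{j,v}$ are independent and have mean $(1+1/K)\mu$. Hence each summand has mean at most $(1+1/K)^Kp(y)\le ep(y)$.
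\end{proof}

The following random procedure tries to make the sums $\sum_{y\in\Cla(v)}\psi_y(f)$ small. Fix a Borel coloring of $V$ with finitely many colors in which distinct points at distance at most $2$ have different colors. We start with a uniformly random $f$. Each variable $v$ has a \emph{list} of clauses, initially $\Cla(v)$. There are rounds $1,\ldots,t$. In each round we go through the colors in order, and every variable $v$ of the current color takes its \emph{turn}:
\begin{itemize}
\item If the sum of $\psi_y(f)$ over the list of $v$ is at most $\xi$, then $v$ \emph{passes} and empties its list.
\item Otherwise $v$ \emph{acts}. It picks a clause $y$ from its list with probability proportional to $\psi_y(f)$, and the values of $f$ on $\Var(y)$ are replaced with fresh random ones. Every clause which shares a variable with $y$ is then put on the lists of all its variables.
\end{itemize}
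An action of $v$ changes values only within distance $1$ of $v$, and lists only within distance $2$. So simultaneous turns do not interfere.

From now on $f$ denotes the final assignment. Let $S$ be the set of variables which act in round $t$, and let
$$
\theta(v):=\min\bigl(K,\max(0,\dist(v,S)-3)\bigr),\qquad U:=\{v\colon\theta(v)<K\}.
$$
Thus $U$ is the set of points within distance $K+2$ of $S$.

\begin{lemma}\label{always}
For every outcome of the procedure and every $v\in V$ we have
$$
\sum_{y\in\Cla(v)}p_{f,\theta}(y)\le\frac1{12K}.
$$
\end{lemma}

\begin{proof}
If $\dist(v,S)\le2$ then $\theta$ vanishes on all the clauses of $v$. The sum is then the load of $v$, which is small enough by \eqref{largeK}.

Otherwise $v$ passed in round $t$ and nothing was put on its list afterwards. For $y\in\Cla(v)$ consider the last pass which removed $y$ from the list of $v$. The values on $\Var(y)$ have not changed since then. There were at most $t$ passes, so $\sum_{y\in\Cla(v)}\psi_y(f)\le t\xi=\frac1{12K}$. Finally $p_{f,\theta}(y)\le\psi_y(f)$, because $\theta$ differs by at most $1$ at adjacent points.
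\end{proof}

\begin{lemma}\label{shatter}
For all $v\in V$ and $n\ge1$, the probability that $v$ lies in a connected subset of $U$ with at least $n$ points is at most $\exp(-n/d^\rho)$.
\end{lemma}

\begin{proof}
We work in the connected component of $v$, which is countable. An \emph{action} is a triple $a=(i,u,y)$ with $1\le i\le t$ and $u\in\Var(y)$. It is \emph{performed} if in round $i$ the variable $u$ acts and picks $y$. Two actions are related if their clauses share a variable. Let $z(a):=\E\psi_y/\xi$, where the mean is taken over a uniformly random assignment. By Lemma~\ref{mean} and \eqref{largeK}, the actions whose clause contains a given variable have total weight at most
\begin{equation}\label{actions}
tK\cdot eKe^{-\sigma K}/\xi\le e^{-4}/K.
\end{equation}

A finite set $\Ga$ of actions \emph{occurs} if all its elements are performed and it contains every performed action which is related to, and earlier than, one of its elements.

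\begin{claim}\label{occurs}
The probability that $\Ga$ occurs is at most $z(\Ga)$.
\end{claim}

\begin{proof}[Proof of Claim]
We may assume that the elements of $\Ga$ belong to different turns. Let the successive values of the variables be read from a table with independent uniform entries. For $a=(i,u,y)\in\Ga$ and $u'\in\Var(y)$ let $f_a(u')$ be the entry $(u',j)$, where $j$ is the number of elements of $\Ga$ which are earlier than $a$ and whose clause contains $u'$. The functions $f_a$ use disjoint sets of entries, so they are independent and uniform. If $\Ga$ occurs then $f_a$ gives the values on $\Var(y)$ at the beginning of the turn of $a$.

Given the table and all the earlier turns, the probability that $a$ is performed with these values is at most $\psi_y(f_a)/\xi$. So given the table, $\Ga$ occurs with probability at most the product of these numbers. It remains to take the mean.
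\end{proof}

Suppose that $a=(i,u,y)$ is performed and $i\ge2$. Then some earlier related action was performed in round $i-1$ or $i$. Indeed, if $u$ acted in round $i-1$ then that action will do. If $u$ passed, then we take the action which later put $y$ on the list of $u$. Define the \emph{history} of a performed action as the smallest set which occurs and contains it. Histories are finite and connected. By what we have just seen, the history of an action in round $t$ has at least $t$ elements.

A \emph{block} is a finite connected set of at least $t$ actions. It \emph{visits} $u$ if it contains an action of the form $(i,u,y)$. By \eqref{actions}, Lemma~\ref{trees} applies to the weights $e^3z$ with $s\equiv1$. It shows that the sum of $z(\Ga)e^{3|\Ga|}$ over the blocks visiting $u$ is at most $1$. Consequently
\begin{equation}\label{blocks}
\sum_{\Ga\text{ visits }u}z(\Ga)e^{2|\Ga|}\le e^{-t}\le d^{-\rho}.
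\end{equation}

We apply Lemma~\ref{trees} once more, now with the blocks as letters. Two blocks are related if they visit points at distance at most $\rho$ from each other. A block $\Ga$ gets the weight $z(\Ga)e^{|\Ga|}$, and $s(\Ga):=|\Ga|$. The hypothesis of the lemma follows from \eqref{blocks}. Using \eqref{blocks} again, we obtain
\begin{equation}\label{families}
\sum_{\mathcal F}\prod_{\Ga\in\mathcal F}z(\Ga)e^{|\Ga|}\le1,
\end{equation}
where $\mathcal F$ runs over the finite connected families of blocks in which some block visits a point within distance $\rho$ of $v$.

Suppose now that $v$ lies in a finite connected set $U'\subset U$ with $|U'|\ge n$. Let $S'$ be the set of points of $S$ within distance $K+2$ of $U'$. Then $|S'|\ge n/d^\rho$, the set $S'$ is connected in $(H')^\rho$, and it has a point within distance $\rho$ of $v$. Take the union of the histories of the actions of $S'$ in round $t$. This set occurs and has at least $|S'|$ elements. Each of its connected components contains one of the histories, so the components form a family $\mathcal F$ as in \eqref{families}. By Claim~\ref{occurs} and \eqref{families}, the probability that such a family exists is at most $\exp(-n/d^\rho)$.
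\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{amplify}]
The procedure of Section~\ref{robust} has a bounded number of steps, and it uses finitely many different probabilities, all rational. So we can drive it by independent uniform \emph{seeds} from a finite set $\Omega$, one seed for each variable. There is $r_0$ such that $f(v)$ and $\theta(v)$ depend only on the seeds in $B_H(v,r_0)$.

Let $D'$ be a bound on the number of clauses of $\Pi'$ containing a variable, and let $\eta$ and $R_0$ be given by Lemma~\ref{slow} for $K$ and $D'$. For large $r$ put $R:=\lfloor(r-r_0)/K\rfloor\ge R_0$. The set of values of $\Pi_r$ is $\Omega$. The clause at $v$ is violated if $v\in U$ and the ball of radius $R$ around $v$ in the induced graph $H'[U]$ has more than $e^{\eta R}$ points. This depends only on the seeds in $B_H(v,r)$. By Lemma~\ref{shatter} we have $p(\Pi_r)\le\exp(-e^{\eta R}/d^\rho)$, which gives (ii) with $\kappa:=\eta/(2K)$.

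Suppose that $\Pi_r$ has a Borel solution on an invariant Borel set. From now on we work inside that set. The solution provides seeds for which $f$, $\theta$ and $U$ are Borel. Define a problem $\Pi''$ with variables $U$ and values $\La'\times K$ as follows. An assignment for $\Pi''$ is \emph{decoded} into an assignment for $\Pi'$: a variable $v\in U$ with value $(b,j)$ gets $f(v)$ if $j<\theta(v)$ and $b$ otherwise, and a variable $v\notin U$ gets $f(v)$. Every clause $y$ of $\Pi'$ which meets $U$ gives a clause of $\Pi''$ with variables $\Var(y)\cap U$, violated when the decoded assignment violates $y$.

This clause fails with probability $p_{f,\theta}(y)$, so by Lemma~\ref{always} the loads of $\Pi''$ are at most $\frac1{12K}$. Moreover $H(\Pi'')=H'[U]$, and by the choice of the seeds its balls of radius $R$ have at most $e^{\eta R}$ points. By Lemma~\ref{slow}, $\Pi''$ has a Borel solution.

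If a clause $y$ of $\Pi'$ does not meet $U$, then $p_{f,\theta}(y)$ is $1$ or $0$ according to whether $f$ violates $y$ or not. It is $0$ by Lemma~\ref{always}. So the decoded assignment is a Borel solution of $\Pi'$, and Lemma~\ref{loads} finishes the proof.
\end{proof}

\section{Local Lemma on uniformly Borel amenable graphs}

\subsection{Analysis of the algorithm with ledgers}\label{analysis}

\begin{theorem}\label{strong}
Let $\Pi$ be bounded by $D$, and let $L$ and $q$ be as in \eqref{constants}. Suppose that $H(\Pi)$ is uniformly Borel amenable and that $p(\Pi)<q^L$. If $\rnd$ is typical, then in the algorithm with ledgers the number of moves of a clause is uniformly bounded. In particular $\Pi$ has a Borel solution.
\end{theorem}

\begin{proof}
Stop the algorithm after finitely many steps, and let $n$ be the largest number of moves made by a clause. We may assume $n\ge2$. The constants in the $O$-notation may depend on $\Pi$, the family of clusters, $\pi$ and $\rnd$. They do not depend on the stopping time or on the particular clause, variable or cluster. We will use the inequality
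\begin{equation}\label{potential}
\|(y+u)^+\|^2\le\|y^++u\|^2=\|y^+\|^2+2\langle y^+,u\rangle+\|u\|^2,
\end{equation}
which holds for all real vectors $y$ and $u$.

\begin{claim}\label{clause-ledger}
For every clause $x$ we have $\|\alpha_x^+\|^2=O(n^{3/2})$.
\end{claim}

\begin{proof}[Proof of Claim]
Consider a move $m$ of $x$ with critical index $j$, and let $u:=\deb_m-8\cre_m-\gamma\mathbf1$. Let $\lambda$ be the vector which determined the ranking in use, and let $M$ be its maximal entry. On $W(m)$ we have $\lambda\le2^{1-j}M$, so \eqref{masses} gives $\langle\lambda,\deb_m\rangle\le2^{2-j}M$. If $j<L$ then $\lambda>2^{-j}M$ on $Q(m)$, and so $8\langle\lambda,\cre_m\rangle\ge2^{2-j}M$. If $j=L$ then $\gamma\langle\lambda,\mathbf1\rangle\ge\gamma M\ge2^{2-L}M$. In both cases $\langle\lambda,u\rangle\le0$.

The clause $x$ has made $O(\sqrt n)$ moves since its ranking was determined, and each changed $\alpha_x$ by $O(1)$. Hence just before the move $m$ we have $\|\alpha_x^+-\lambda\|=O(\sqrt n)$, and so $\langle\alpha_x^+,u\rangle\le O(\sqrt n)$. By \eqref{potential}, each of the at most $n$ moves of $x$ increases $\|\alpha_x^+\|^2$ by at most $O(\sqrt n)$.
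\end{proof}

\begin{claim}\label{cluster-ledger}
For every cluster $C$ we have $\|\beta_C^+\|^2=O(n^{3/2}\log n)$.
\end{claim}

\begin{proof}[Proof of Claim]
There are $O(1)$ clauses with a variable in $C$, and no two of them move in the same step. List their moves chronologically, and cut the list after each move at which operation (4) is triggered. We obtain $O(\sqrt n)$ \emph{periods}. Each period has $O(\sqrt n)$ moves, and within a period each of these clauses uses a single ranking.

Fix a period. For $F\subset C$ let $N(F)$ be the number of its moves $m$ with $W(m)\cap F\ne\emptyset$, and let $I(F)$ be the number of those with $Q(m)\subset F$. We first show that
\begin{equation}\label{isoperimetric}
9I(F)-N(F)\le O(\log n).
\end{equation}
Consider the following scheme on $F$. The letters are the pairs $(x,j)$ for which the part $W_j$ of the ranking of $x$ meets $F$. If $Q_j\subset F$ then the letter has the data $W_j$, $Q_j$, $E_j$ and $q$, which is allowed by \eqref{markov}. Otherwise it is blank on $W_j\cap F$. Every letter is related to at most $LD^2$ letters, so we may give all of them the weight $z:=1/(3LD^2)$. Since $\pi$ has finite image, only finitely many schemes arise in this way.

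The moves counted by $N(F)$ form a word which is legal from the counters at the beginning of the period. Since $q=z^9$, the left-hand side of \eqref{incompressible} for this word is $(3LD^2)^{9I(F)-N(F)}$. This proves \eqref{isoperimetric}.

For $\lambda\in[0,\infty)^C$ and a move $m$ let
$$
\Phi_m(\lambda):=9\min_{Q(m)}\lambda-\max_{W(m)\cap C}\lambda,
$$
where the first term is omitted if $Q(m)\not\subset C$, and the second is omitted if $W(m)\cap C=\emptyset$. If $u$ is the change of $\beta_C$ in the move $m$, then by operation (2) we have $\langle\beta_C^+,u\rangle=\Phi_m(\beta_C^+)$, with $\beta_C$ taken just before the move.

Now let $\lambda$ be the value of $\beta_C^+$ at the beginning of the period. Then $\max\lambda=O(n)$, and throughout the period $\|\beta_C^+-\lambda\|=O(\sqrt n)$. By \eqref{potential}, during the period $\|\beta_C^+\|^2$ grows by at most $2\sum_m\Phi_m(\lambda)+O(n)$. With $F_s:=\{v\in C\colon\lambda(v)>s\}$, inequality \eqref{isoperimetric} gives
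$$
\sum_m\Phi_m(\lambda)=\int_0^{\max\lambda}\bigl(9I(F_s)-N(F_s)\bigr)\,ds\le O(n\log n).
$$
We sum over the $O(\sqrt n)$ periods to obtain the claim.
\end{proof}

For $v\in V$ let $\deb(v):=\sum_m\deb_m(v)$ and $\cre(v):=\sum_m\cre_m(v)$, where the sums run over all the moves made so far. The two claims give
\begin{align*}
9\cre(v)-\deb(v)&=\sum_{C\ni v}w(C)\beta_C(v)\le O(n^{4/5}),\\
\deb(v)-8\cre(v)&\le\sum_{x\in\Cla(v)}(\alpha_x(v)+\gamma n)\le\gamma Dn+O(n^{4/5}).
\end{align*}
Adding these, we get $\cre(v)\le\gamma Dn+O(n^{4/5})$. Let $x$ be a clause which has made $n$ moves. By \eqref{masses},
$$
\frac n2\le\sum_{v\in\Var(x)}\cre(v)\le\gamma D^2n+O(n^{4/5})=\frac n4+O(n^{4/5}).
$$
Hence $n$ is bounded independently of the stopping time.
\end{proof}

\subsection{Borel Local Lemma}
For case (b) of Theorem~\ref{main} we need the following result.

\begin{theorem}[Bernshteyn and Weilacher {\cite[Theorem 1.29]{BW}}]\label{bw}
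A bounded problem $\Pi$ with $\si(H(\Pi))\le s$ and $p(\Pi)(e\De)^{s+1}\le1$ has a Borel solution.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We may discard the variables which are in no clause, and by Lemma~\ref{finite} we may assume that $\Pi$ is bounded by some $D\ge2$. Let $H:=H(\Pi)$. By Theorem~\ref{amplify} it is enough to find a Borel solution of $\Pi_r$ for one large $r$. The problem $\Pi_r$ is bounded by $D^{2r}$, the degrees in $\Rel(\Pi_r)$ are at most $D^{4r}$, and $H(\Pi_r)=H^{2r}$.

In case (a) the graph $H^{2r}$ is uniformly Borel amenable by Lemma~\ref{transfer}. With $D^{2r}$ in place of $D$, the threshold $q^L$ of Theorem~\ref{strong} is $\exp(-O(r^2))$. For large $r$ this exceeds $\exp(-e^{\kappa r})$, so Theorem~\ref{strong} applies to $\Pi_r$.

In case (b), Lemma~\ref{transfer} gives $\si(H^{2r})\le\si(\Rel(\Pi)^{2r+1})$. Since $\si(\Rel(\Pi)^r)$ is non-decreasing in $r$, there are infinitely many $r$ for which $s:=\si(H^{2r})$ satisfies $s+1\le e^{\kappa r/2}$. For large such $r$ we have $\exp(-e^{\kappa r})(eD^{4r})^{s+1}\le1$, so Theorem~\ref{bw} applies to $\Pi_r$.
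\end{proof}

\subsection{Measurable Local Lemma}
We use two more known results.

\begin{theorem}[Bernshteyn {\cite[Theorem 2.20]{Ber23}}]\label{ber}
A bounded problem $\Pi$ with $p(\Pi)\De^8<2^{-15}$ has a $\nu$-measurable solution for every Borel probability measure $\nu$ on $V$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.8(b)]{CJMST23}}]\label{generic}
Let $G$ be a locally finite Borel graph on a Polish space. There is a comeager Borel union of connected components of $G$ on which the asymptotic separation index is at most $1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{meas}]
The variables which are in no clause can be given a constant value. For the second statement, apply Theorem~\ref{generic} to $H(\Pi)$. By Lemma~\ref{transfer}, the restriction of $\Pi$ to the resulting invariant set satisfies condition (b) of Theorem~\ref{main}.

Now let $\nu$ be a Borel probability measure on $V$. Using Lemma~\ref{finite} and pushing $\nu$ forward, we may assume that $\Pi$ is bounded by some $D$. By the Feldman-Moore theorem the components of $H(\Pi)$ are the orbits of a countable group $\{g_1,g_2,\ldots\}$ of Borel bijections. After replacing $\nu$ with $\sum_i2^{-i}(g_i)_*\nu$, we may assume that every null set lies in an invariant null Borel set.

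For large $r$ we have $\exp(-e^{\kappa r})D^{32r}<2^{-15}$, so $\Pi_r$ has a $\nu$-measurable solution by Theorem~\ref{ber}. This solution is Borel on some invariant conull Borel set. By Theorem~\ref{amplify}, $\Pi$ has a Borel solution on that set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
The graph $\Rel(\Pi)$ is the Schreier graph of the action of the subgroup generated by the elements $\gamma_j^{-1}\gamma_i$. If $\Ga$ is amenable then so is this subgroup, and we apply Lemma~\ref{examples} and Theorem~\ref{main}. The second statement is a special case of Theorem~\ref{meas}.
\end{proof}

\appendix
\section{Some auxiliary lemmas}

The first lemma is well known, see \cite{ET}.

\begin{lemma}\label{examples}
Borel graphs of uniformly subexponential growth, and Schreier graphs of Borel actions of finitely generated amenable groups, are uniformly Borel amenable.
\end{lemma}

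\begin{proof}
In the first case let $\phi_x(u)$ be proportional to $(1+\delta)^{-\dist(x,u)}$. For adjacent $x,y$ the ratio $\phi_x/\phi_y$ lies between $(1+\delta)^{-2}$ and $(1+\delta)^2$. By the growth assumption, for large $R$ the mass of $\phi_x$ outside $B(x,R)$ is at most $\delta$ for all $x$, and we move this mass to $x$. This gives Definition~\ref{uba} with $O(\delta)$ in place of $\delta$.

In the second case take a finite non-empty subset $F$ of the group with $|F\gamma\,\triangle\,F|\le\delta|F|$ for all generators $\gamma$. Let $\phi_x$ be the image of the uniform measure on $F$ under the map $g\mapsto g.x$.
\end{proof}

\begin{lemma}\label{transfer}
Let $\Pi$ be a problem, $G:=\Rel(\Pi)$ and $H:=H(\Pi)$. Then $\si(H^r)\le\si(G^{r+1})$ and $\si(G^r)\le\si(H^{r+1})$ for all $r\ge1$. If $\Pi$ is bounded and $G$ is uniformly Borel amenable, then so is every $H^r$.
\end{lemma}

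\begin{proof}
We may assume that every variable is in some clause. Choose Borel maps $c\colon V\to X$ and $c'\colon X\to V$ with $c(v)\in\Cla(v)$ and $c'(x)\in\Var(x)$. Both maps are finite-to-one and increase distances by at most $1$. Pulling back partitions gives the two inequalities. If the measures $\phi_x$ witness Definition~\ref{uba} for $G$ and $\delta$, then the measures $c'_*\phi_{c(v)}$ witness it for $H^r$ and $(r+1)\delta$.
\end{proof}

In the last lemma we use a result of Bernshteyn and Yu \cite[Lemma 1.17]{BY}: every Borel problem with $p(\Pi)\De^\De<1$ has a Borel solution.

\begin{lemma}\label{finite}
Let $\Pi$ be a problem which satisfies \eqref{S} and in which every variable is in some clause. There are a bounded problem $\widehat\Pi$ with variables $\widehat V$ and a Borel surjection $V\to\widehat V$ such that $\widehat\Pi$ satisfies \eqref{S} and $\Rel(\widehat\Pi)=\Rel(\Pi)$. Moreover, if $\widehat\Pi$ has a Borel solution on an invariant Borel set, then the preimage of this set is invariant and $\Pi$ has a Borel solution on it.
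\end{lemma}

\begin{proof}
Call $u,v\in V$ equivalent if $\Cla(u)=\Cla(v)$. The classes $[v]$ are finite, so they form a standard Borel space $\widehat V$. Each set $\Var(x)$ is a union of at most $2^\De$ classes.

Let $b\in\N$ be large. Every function $g\colon V\to\La^b$ defines a problem $\Pi_g$ with variables $\widehat V$, values $b$ and clauses $X$. The variables of $x$ are the classes contained in $\Var(x)$, and $f\colon\widehat V\to b$ violates $x$ if the function $v\mapsto g(v)(f([v]))$ violates $x$ in $\Pi$. Let $p_g(x)$ be the probability of failure of $x$ in $\Pi_g$.

Let $g$ have independent random values. Then $p_g(x)$ is an average of indicator variables of mean $p(x)$, one for each choice of $f$ on the classes in $\Var(x)$. Two choices which differ on every class give independent indicators. So the variance of $p_g(x)$ is at most $2^\De/b$. Let $\eps$ be as in \eqref{S}. By Chebyshev's inequality, for large $b$ the event $p_g(x)>p(x)+\eps/2$ has probability at most $\frac12\De^{-\De}$.

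These events form a Borel problem with values in $\La^b$ and dependency graph $\Rel(\Pi)$. By the result quoted above, there is a Borel function $g$ with $p_g\le p+\eps/2$. By \ref{F2}, the problem $\widehat\Pi:=\Pi_g$ satisfies \eqref{S} with $\eps/2$. The remaining properties hold by construction.
\end{proof}

\end{document}
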